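\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{fact}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{alg}{Algorithm}
\numberwithin{equation}{section}
\newcommand{\eps}{\epsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Av}{\mathbf E}
\newcommand{\one}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\cV}{\mathcal V}
\newcommand{\X}[1]{X^{(#1)}}
\newcommand{\Y}[1]{Y^{(#1)}}
\newcommand{\y}[1]{y^{(#1)}}
\newcommand{\ip}[1]{\langle #1\rangle}
\newcommand{\Ln}[1]{\Big\|\,#1\,\Big\|_{L^\ell}}
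\newcommand{\tv}{d_{\mathrm{TV}}}
\DeclareMathOperator{\rad}{rad}
\DeclareMathOperator{\wid}{wid}
\DeclareMathOperator{\sgn}{sign}

\title{Learning from Untrusted Batches with Optimal Error\\ in Polynomial Time}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In the untrusted batches model of Qiao and Valiant, each of $N$ users reports $k$ samples from a distribution $\delta$-close to an unknown $p$ on $[n]$, except that an $\eps$-fraction of the reports are written by an adversary who has read the others. The best possible error in total variation is $\Theta(\delta+\eps/\sqrt k)$. Known polynomial time algorithms lose a factor of $\sqrt{\log(1/\eps)}$, and it has been suggested that this loss is inherent.

We remove it. Our polynomial time algorithm has error $O(\delta+\eps/\sqrt k+\sqrt{n/(Nk)})$, which is the minimax rate in every parameter. When $p$ is close to an $s$-piece, degree-$d$ polynomial, we obtain the optimal error from $O(\ell/\eps^2+\ell\,\mathrm{polylog}\,k)$ batches, where $\ell=s(d+1)$. This answers a question of Chen, Li, and Moitra whenever $\eps\le1/\mathrm{polylog}\,k$. For constant $\eps$ we show that some such additive term is necessary, assuming the hardness of a planted sparse vector problem that we prove is hard for low-degree polynomials. The main idea is to compute the weight of a batch from one part of it and the estimate from another, so that filtering introduces no bias.
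\end{abstract}

\section{Introduction}

The problem of \emph{learning from untrusted batches}, posed by Qiao and Valiant \cite{QV18}, is as follows.
\begin{enumerate}
\item[(a)] There are $N$ batches of $k$ elements of $[n]$. At least $(1-\eps)N$ of them are good. The $i$-th good batch consists of independent draws from a distribution $p_i$ within total variation distance $\delta$ of a target $p$.
\item[(b)] An adversary reads the good batches and then supplies the remaining ones.
\end{enumerate}
The task is to estimate $p$. Qiao and Valiant showed that the optimal error is $\Theta(\delta+\eps/\sqrt k)$, using an algorithm that takes time exponential in $n$.

Chen, Li, and Moitra \cite{CLM20a} obtained error $O(\delta+\eps^{1-1/t}\sqrt{t/k})$ in polynomial time for each fixed $t$. Their main theorem treats distributions close to an $s$-piece, degree-$d$ polynomial, and uses a number of batches that scales as $(sd\log n)^{O(t)}$. Jain and Orlitsky \cite{JO20a} independently obtained error $O(\delta+\eps\sqrt{\log(1/\eps)/k})$ for general distributions in polynomial time. For piecewise polynomials, the number of batches needed for that error was then reduced in \cite{CLM20b,JO20b}, and brought within logarithmic factors of $sd/\eps^2$ in \cite{JO21}.

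The factor $\sqrt{\log(1/\eps)}$ has survived all of this work. Chen, Li, and Moitra \cite{CLM20b} asked whether $O(sd/\eps^2)$ batches and error $O(\delta+\eps/\sqrt k)$ can be had in polynomial time, and thought it plausible that the factor is unavoidable. This is our question: \emph{Can an efficient algorithm attain the optimal error, and with how many batches?}

\subsection{Our Results}

We first settle the problem for general distributions.

\begin{thm}[See Theorem~\ref{thm:basic} for formal statement]
For every $\eps\le0.49$ and every $N$, a polynomial time algorithm estimates $p$ with total variation error
\[O\Big(\delta+\frac{\eps}{\sqrt k}+\sqrt{\frac n{Nk}}\Big).\]
\end{thm}

The first two terms are necessary by \cite{QV18}, and the third is necessary even with no adversary. In particular, $O(n/\eps^2)$ batches give the optimal error. Our main result extends this to the setting of \cite{CLM20a}.

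\begin{thm}[See Theorem~\ref{thm:shape} for formal statement]
Let $p$ be $\eta$-close to an $s$-piece, degree-$d$ polynomial, and let $\ell=s(d+1)$. A polynomial time algorithm estimates $p$ with error $O(\eta+\delta+\eps/\sqrt k)$ from
\[O\big(\ell/\eps^2+\ell\,\mathrm{polylog}\,k\big)\]
batches.
\end{thm}

For $\eps\le1/\mathrm{polylog}\,k$ this is $O(\ell/\eps^2)$, the bound requested in \cite{CLM20b}. Already for histograms, that many batches are needed with no adversary. The exponent in our additive term is large, and we have not optimized it. One would like to delete the term altogether, but this appears to be impossible.

\begin{thm}[See Theorem~\ref{thm:lower} for formal statement]
Fix $\eps$, and assume that the planted sparse vector problem of Section~\ref{sec:lower} has no polynomial time test. Then there are $n,k=\ell^{\Theta(1)}$ for which any polynomial time algorithm that learns $O(\ell)$-piece histograms with error $O(1/\sqrt k)$ needs $\Omega(\ell\log k)$ batches.
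\end{thm}

This last result is conditional. What we prove unconditionally is the reduction, and that polynomials of degree $\ell^{1/5}$ cannot solve the planted problem.

\subsection{Our Techniques}

Earlier filters downweight suspicious batches and average the rest. This biases the good batches, so they may discard only an $O(\eps)$ fraction of them. We instead split each batch at random into three parts. The first part determines the weight, and the other two are used for testing and estimation. The parts of a good batch are independent, so any fixed weighting rule leaves it unbiased. We can therefore discard a \emph{constant} fraction of the good data, which lets us filter at a constant number of standard deviations. Most of the technical work goes into showing that this remains valid for a rule chosen from the corrupted data, with no logarithmic loss in the number of batches.

\subsection{Related Work}

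The use of Grothendieck's inequality in this problem is due to Jain and Orlitsky \cite{JO20a}, and filtering directly with the semidefinite solution is due to \cite{CLM20b}. The multiscale view of unions of intervals appears in \cite{CLM20a}. Data-dependent interval partitions, and the reduction to small sets of cells, come from \cite{JO20b,JO21}. Splitting one observation into independent parts is known in selective inference as data fission \cite{LDWR}. We do not know of an earlier use of it to remove the bias of a filter.

Kamath, Majid, Moitra, Mouzakis, and Ullman \cite{KMMMU26} recently studied the stronger adversary who may \emph{replace} clean batches. They obtain error $O(\eps\sqrt{\log(1/\eps)/k})$ and a statistical query lower bound that matches it for $k\ge\log(1/\eps)$. Our results concern the model of \cite{QV18,CLM20a,CLM20b,JO20a}, in which batches are only \emph{added}, and our proof relies on every good batch being present. The same distinction arises for Gaussian mean estimation. There, replacements force the logarithm on statistical query algorithms \cite{DKS17}, while additions do not \cite{DKKLMS18,DKPP23}. Those algorithms isolate $O(\log(1/\eps))$ Euclidean directions and treat them by brute force. Ours has no such step.

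Computational barriers for robust sparse estimation appear in \cite{DKS17,BB19}. Our low-degree calculation follows Mao and Wein \cite{MW21}. Such bounds are evidence of hardness and can fail to predict it; see \cite{JV26}.

\subsection{Organization}

Section~\ref{sec:overview} outlines the argument, and Section~\ref{sec:prelim} fixes the model and tools. Section~\ref{sec:basic} gives the algorithm and treats general distributions. Section~\ref{sec:shape} treats piecewise polynomials. Section~\ref{sec:conc} proves the concentration bounds used in both, and Section~\ref{sec:lower} proves the lower bound. Appendix~\ref{app:large} handles constant $\eps$.

\section{High-Level Argument}\label{sec:overview}

\subsection{Filtering Without Bias}

Suppose that $\delta=0$ and that we have a preliminary estimate $q$. Let $\X1,\X2,\X3$ be the frequency vectors of the three parts of a batch, each of size $k$, and let $\Y t=\sqrt k(\X t-q)$. We give the batch the weight $w=\exp(-\ip{\Y1,A\Y1})$ for a matrix $A\succeq0$, and we output the weighted mean of $\X2$. The good batches contribute no bias, whatever $A$ is.

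To choose $A$, we look at the average of $w\ip{\Y2,M\Y3}$ for test matrices $M$. If $q$ is accurate, this is nearly zero on good batches. In a bad batch, the three random parts resemble one another. So the average measures the weighted second moment of the bad batches alone. While it exceeds $C\eps$ for some $M$, we add a small multiple of $M$ to $A$. The bad batches have total weight at most $\eps$, so this stops while $A$ is still bounded. The bad second moment is then $O(\eps)$. By Cauchy--Schwarz, the bad batches move the estimate by $O(\sqrt{\eps\cdot\eps}/\sqrt k)$. Iterating removes the need for an accurate $q$.

\subsection{One Filter per Scale}

For piecewise polynomials it suffices to estimate the mass of every union of $\ell$ intervals. Such a set splits into one piece for each scale $j$, where the $j$-th piece has mass $O(2^{-j})$. Testing all scales with a single matrix costs a polylogarithmic factor in the number of batches. We avoid this by running one filter per scale and multiplying the weights, which gives errors that are summable over $j$. Only $O(\log k)$ scales are needed, because whatever remains lies inside a set of mass $O(1/\sqrt k)$ that we already control.

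\section{Technical Preliminaries}\label{sec:prelim}

\subsection{Notation}

We write $a\lesssim b$ for $a\le Cb$ with $C$ an absolute constant. The probability simplex is $\Delta^n$. For $x\in\R^n$, let $x(S)=\sum_{z\in S}x_z$. The family of unions of at most $\ell$ intervals of $[n]$ is $\cA_\ell$, and $\|x\|_{\cA_\ell}=\max_{S\in\cA_\ell}|x(S)|$.

For $M\succeq0$, let $\|x\|_M=\ip{x,Mx}^{1/2}$, and let $d_M$ be the diagonal of $M$ as a vector. If $d_M\le1$ entrywise, then $\|x\|_M\le\|x\|_1$. The Gram matrix of a map $u$ from $[n]$ to a Hilbert space has entries $\ip{u(z),u(z')}$.

For a bounded set $\Theta$ of vectors, let $\rad(\Theta)=\sup_{\theta\in\Theta}\|\theta\|_2$ and $\wid(\Theta)=\E\sup_{\theta\in\Theta}|\ip{g,\theta}|$, where $g$ is standard Gaussian. The symbols $\varepsilon_i$ denote signs, and $\circ$ is the entrywise product.

\subsection{The Generative Model}

Batches are generated as in (a) and (b), and then listed in an order chosen by the adversary. We write $G$ and $B$ for the sets of good and bad batches. The algorithm knows the parameters of the problem. A distribution is \emph{$(\eta,s)$-piecewise degree-$d$} if it is within total variation distance $\eta$ of a distribution that agrees with a polynomial of degree at most $d$ on each of $s$ intervals partitioning $[n]$.

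A small absolute constant $\eps_1$ is fixed in Section~\ref{sec:contract}. Given $\ell\ge2$, an instance is in \emph{standard form} if every batch has $3k$ samples and
\begin{equation}\label{eq:standard}
\alpha:=\sqrt{\ell/N}\le\eps,\qquad \delta\sqrt k\le\eps,\qquad\eps\le\eps_1.
\end{equation}

\begin{lem}\label{lem:standard}
Let $\eps\le\eps_1/2$ and $\cE=\delta+\eps/\sqrt k+\sqrt{\ell/(Nk)}$. Either the pooled empirical distribution has $\cA_\ell$ error $O(\cE)$ with probability $1-O(e^{-\ell})$, or cutting up the batches gives an instance in standard form with $N'\ge N$, $k'\le k$ and $\eps'/\sqrt{k'}=\sqrt6\,\cE$.
\end{lem}
\begin{proof}
Let $k'=\min(\lfloor k/3\rfloor,\lfloor\eps_1^2/(6\cE^2)\rfloor)$. If $k'=0$, then $k\le2$ or $\cE\gtrsim1$. The pooled distribution has error $O(\delta+\eps+\sqrt{\ell/(Nk)})$ by the VC inequality, so the first alternative holds.

Otherwise, cut each batch into $\lfloor k/(3k')\rfloor$ batches of size $3k'$, so that $N'\ge Nk/(6k')$. Put $\eps'=\sqrt{6k'}\,\cE$. Then \eqref{eq:standard} holds. Also $\eps'\ge\min(\sqrt k\,\cE,\eps_1/\sqrt2)\ge\eps$, so $\eps'$ bounds the fraction of bad batches.
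\end{proof}

\subsection{Probabilistic Toolkit}

In these facts the signs $\varepsilon_i$ are independent and uniform.

\begin{fact}[Grothendieck's inequality]\label{fact:groth}
If $u_a,u'_b$ are vectors of norm at most $1$ and $Q$ is a real matrix, then $|\sum_{a,b}Q_{ab}\ip{u_a,u'_b}|\le8\max_{S,S'}|\sum_{a\in S,b\in S'}Q_{ab}|$.
\end{fact}

\begin{fact}[Symmetrization and contraction \cite{LT91}]\label{fact:sym}
Let $t\ge1$. For independent $X_i$, the $L^t$ norm of $\sup_f|\sum_i(f_i(X_i)-\E f_i(X_i))|$ is at most twice that of $\sup_f|\sum_i\varepsilon_if_i(X_i)|$. If $\varphi$ is $1$-Lipschitz and $\varphi(0)=0$, the $L^t$ norm of $\sup_{x\in T}|\sum_i\varepsilon_i\varphi(x_i)|$ is at most twice that of $\sup_{x\in T}|\sum_i\varepsilon_ix_i|$.
\end{fact}

\begin{fact}[Dudley's inequality for VC classes {\cite[Chapter 8]{Ver18}}]\label{fact:dudley}
Let $\cS\subseteq\cA_m$, let $z_a\in[n]$ and $c_a\in\R$, and put $H^2=\max_{S\in\cS}\sum_{a:z_a\in S}c_a^2$. For $t\le m$, the $L^t$ norm of $\max_{S\in\cS}|\sum_{a:z_a\in S}\varepsilon_ac_a|$ is
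\[\lesssim\sqrt m\,H\sqrt{\log(e\|c\|_2/H)}\lesssim\sqrt m\,H^{2/3}\|c\|_2^{1/3}.\]
\end{fact}

\begin{fact}[Majorizing measures \cite{Tal14}]\label{fact:mm}
Every bounded $\Theta\subset\R^N$ has subsets $T_0,T_1,\dots$ with $|T_h|\le2^{2^h}$ and $\sup_{\theta\in\Theta}\sum_h2^{h/2}\,\mathrm{dist}_2(\theta,T_h)\lesssim\wid(\Theta)$.
\end{fact}

\section{Optimal Learning from Untrusted Batches}\label{sec:basic}

\begin{thm}\label{thm:basic}
Let $\eps\le0.49$ and $0<\beta<1/2$. There is an algorithm running in time $\mathrm{poly}(n,N,k,\log(1/\beta))$ that, with probability at least $1-\beta$, outputs a distribution $\hat p$ with
\[\tv(\hat p,p)\lesssim\delta+\frac{\eps}{\sqrt k}+\sqrt{\frac{n+\log(1/\beta)}{Nk}}.\]
\end{thm}

We describe the algorithm in the generality needed for Section~\ref{sec:shape}. For Theorem~\ref{thm:basic} alone, the reader may take $\Lambda=b_j=1$ throughout. We assume standard form.

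\subsection{The Algorithm}

The algorithm is given \emph{test sets} $\cM_0,\dots,\cM_{\Lambda-1}$, where $\Lambda^{10}\eps\le\eps_1$. Each is a compact convex set of matrices $M\succeq0$ with $d_M\le1$. It contains $0$, and linear functions can be maximized over it by semidefinite programming. For $j\ge1$, we also require that $M\in\cM_j$ implies $d_Md_M^\top\in\cM_j$. Put $b_j=j+1$.

Split batch $i$ uniformly at random into three parts of size $k$, with frequency vectors $\X1_i,\X2_i,\X3_i$. Let $X_i$ be the frequency vector of the whole batch. For a quantity $f_i$ that depends on batch $i$ and its split, define
\[\Av_Gf=\frac1N\sum_{i\in G}\E_{\rm split}f_i,\qquad\Av_Bf=\frac1N\sum_{i\in B}\E_{\rm split}f_i,\qquad\Av f=\Av_Gf+\Av_Bf.\]
Given a current estimate $q$, let $\Y t_i=\sqrt k(\X t_i-q)$ and $Y_i=\sqrt k(X_i-q)$. For a small absolute constant $\gamma$ and a current error bound $\rho$, set
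\[\lambda_j=\frac{\rho+\Lambda^{10}\rho^2}{b_j^4},\qquad\gamma_j=\frac{\gamma\,b_j^4}{1+\Lambda^{10}(\rho+\rho^2)},\qquad T=4k\Lambda^4.\]

\begin{center}\fbox{\parbox{0.92\linewidth}{
\begin{alg}\textsc{SplitAndLearn}

Start with $q$ uniform and $\rho=2\sqrt k$. While $\rho\ge\eps/\eps_1$, perform the following round.
\begin{enumerate}[itemsep=2pt]
\item For each $j$, set $A_j=0$ and repeat:
\begin{enumerate}
\item Find $M\in\cM_j$ maximizing $\Psi(M)=\Av\big[\exp(-\|\Y1\|_{A_j}^2)\ip{\Y2,M\Y3}\big]$.
\item If $\Psi(M)\le10\lambda_j/\gamma$, stop. Otherwise add $\gamma_jM/T$ to $A_j$.
\end{enumerate}
\item Let $w=\exp(-\sum_j\|\Y1\|_{A_j}^2)$. Replace $q$ by $\Av[w\X2]/\Av[w]$, and halve $\rho$.
\end{enumerate}
Output $q$.
\end{alg}}}\end{center}

\begin{remark}
Every quantity averaged by $\Av$ is polynomially bounded. Fresh random splits therefore estimate all the averages to any inverse polynomial accuracy, in polynomial time and with total failure probability $e^{-\ell}$. The semidefinite programs can be solved to the same accuracy. Since $\lambda_j\ge\eps/\Lambda^4$ and $\eps\ge N^{-1/2}$, these errors are absorbed by the constants below, and we omit them.
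\end{remark}

\subsection{Deterministic Conditions}

For $i\in G$, let $\y t_i=\sqrt k(\X t_i-p_i)$. Over the draw of the data and the splits, these vectors are independent and have mean zero. We ask that the following hold for all $j$ and $t$, all $M\in\cM_j$, all $S\in\cA_\ell$, and all choices of $A_j\in b_j^4\cM_j$.
\begin{enumerate}[label=(\Roman*)]
\item $\ip{d_M,p}+1/k+\Av_G\|\y t\|_M^2\lesssim b_j^{-16}$, and $\Av_G[\y t(S)^2]\lesssim1$.
\item $\big|\Av_G[\exp(-\|\y1\|_{A_j}^2)\ip{\y2,M\y3}]\big|\lesssim b_j^{-16}\eps$.
\item The vector $x=\Av_G[\exp(-\sum_{j'}\|\y1\|_{A_{j'}}^2)\,\y2]$ satisfies $\|x\|_M\lesssim b_j^2\eps$ and $|x(S)|\lesssim\eps$.
\item There are $M_j\in\cM_j$, depending on $S$, such that every $X\in\Delta^n$ satisfies
\[\sqrt k\,|X(S)-p(S)|\lesssim1+\sum_j\|\sqrt k(X-p)\|_{M_j}.\]
\end{enumerate}
The implied constants will not depend on $\gamma$ or $\eps_1$. Our test sets may depend on the data, so we verify the conditions for larger sets that do not.

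\begin{defn}\label{def:K}
Let $1/(2\sqrt k)\le\sigma^2\le1$, and let $R=(r_1,\dots,r_D)$ be a list of nonnegative integers. The set $\cK(\sigma,R)$ consists of the Gram matrices of sums $u_1+\dots+u_D$ of the following kind. The map $u_a$ has norm at most $2^{-r_a}$ everywhere. It is constant on each of at most $24\cdot4^{r_a}\ell$ disjoint intervals, and vanishes outside them. These intervals have total $p$-mass at most $C_04^{r_a}\sigma^2$. Here $C_0\ge1$ is an absolute constant fixed in Lemma~\ref{lem:contain}.
\end{defn}

By the triangle inequality in $L^2(p)$, every $M\in\cK(\sigma,R)$ has $\ip{d_M,p}\lesssim D^2\sigma^2$. The next lemma is proved in Section~\ref{sec:conc}.

\begin{lem}\label{lem:conc}
Let $\cK_j=\cK(\sigma_j,R_j)$ for $0\le j<\Lambda$, with $\sigma_0=1$ and $D_j=|R_j|$. Suppose that either $\Lambda=1$ or $D_j\le b_j$ for all $j$, and that
\begin{equation}\label{eq:phi}
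\phi_j:=b_j^4D_j^4\big((\sigma_j+\alpha)^{1/4}\alpha+\delta\big)\lesssim b_j^{-17}\eps\quad\text{for all }j.
\end{equation}
With probability $1-O(e^{-\ell})$, conditions (II) and (III) hold with $\cK_j$ in place of $\cM_j$, the second part of (I) holds, and $\Av_G\|\y t\|_M^2\le\ip{d_M,p}+O(b_j^{-16})$ for all $M\in\cK_j$.
\end{lem}

\subsection{Analysis of the Filter}

Assume (I)--(IV). Consider a round that begins with
\begin{equation}\label{eq:inv}
\|\sqrt k(q-p)\|_M\le b_j^2\rho\qquad\text{for all }j\text{ and }M\in\cM_j.
\end{equation}
This is true in the first round. For $i\in G$ we have $\Y t_i=\y t_i+h_i$, where $h_i=\sqrt k(p_i-q)$. Since $\delta\sqrt k\le\eps\le\rho$, we have $\|h_i\|_M\le3b_j^2\rho$ for $M\in\cM_j$.

\begin{lem}[Good batches]\label{lem:good}
Let $A\in\gamma_j\cM_j$ and $w=\exp(-\|\Y1\|_A^2)$. Then $|\Av_G[w\ip{\Y2,M\Y3}]|\lesssim\lambda_j$ for all $M\in\cM_j$.
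\end{lem}
\begin{proof}
By (I), replacing $\Y2,\Y3$ with $\y2,\y3$ changes the average by $O(b_j^2\rho\cdot b_j^{-8}+b_j^4\rho^2)$. The function $x\mapsto e^{-x^2}$ is $1$-Lipschitz, so $w_i$ differs from $\exp(-\|\y1_i\|_A^2)$ by at most $\|h_i\|_A\le3b_j^4\rho$. By (I) again, making this replacement costs $O(b_j^{-12}\rho)$. What is left is bounded by (II).
\end{proof}

\begin{lem}[Bad batches]\label{lem:bad}
Let $w_i\in[0,1]$ be any weights, which may depend on the splits. Put $V(M)=\Av_B[w\|Y\|_M^2]$ and $V^*=\max_{M\in\cM_j}V(M)$. For all $M\in\cM_j$ and $t,t'\in\{1,2,3\}$,
\[\big|\Av_B[w\ip{\Y t,M\Y{t'}}]-V(M)\big|\le V^*/10+O(\lambda_j).\]
\end{lem}
\begin{proof}
Let $M$ be the Gram matrix of $u$, and fix a bad batch $i$. The norm $\|\Y t_i-Y_i\|_M$ is $k^{-1/2}$ times the norm of a sum of $k$ centered values of $u$, sampled from the batch without replacement. Each summand has norm at most $2$ and second moment at most $\ip{d_M,X_i}$. Sampling with replacement can only increase the expectation of a convex function of the sum \cite{Hoe63}. Expanding the fourth power gives
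\[\E_{\rm split}\|\Y t_i-Y_i\|_M^4\le3\ip{d_M,X_i}^2+4\ip{d_M,X_i}/k\lesssim(\ip{d_M,X_i}+1/k)^2.\]
Apply Cauchy--Schwarz, first over the split and then over $i\in B$, to get
\[\Xi:=\max_t\Av_B[w\|\Y t-Y\|_M^2]\lesssim\sqrt{\eps\,\Av_B[w\ip{d_M,X}^2]}+\eps/k.\]
If $j=0$, this is $O(\eps)=O(\lambda_0)$. If $j\ge1$, write $\ip{d_M,X_i}=\ip{d_M,q}+\ip{d_M,Y_i}/\sqrt k$. Since $d_Md_M^\top\in\cM_j$, we obtain
\[\Xi\lesssim\eps\ip{d_M,q}+\sqrt{\eps V^*/k}+\eps/k.\]
For the same reason, \eqref{eq:inv} and (I) give $\ip{d_M,q}\le\ip{d_M,p}+b_j^2\rho/\sqrt k\lesssim b_j^{-16}+b_j^{-6}\rho$. Also $\eps/k\lesssim\lambda_j$. So in both cases $\Xi\lesssim\lambda_j+\sqrt{\lambda_jV^*}$. The difference in the lemma is at most $2\sqrt{V^*\Xi}+\Xi$, and Young's inequality finishes the proof.
\end{proof}

\begin{lem}\label{lem:filter}
If $\gamma$ is small enough, the $j$-th filter stops after fewer than $T$ updates. At that point $A_j\in\gamma_j\cM_j$, and
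\[\Av_B\big[\exp(-\|\Y1\|_{A_j}^2)\,\|\Y2\|_M^2\big]\lesssim\lambda_j/\gamma\qquad\text{for all }M\in\cM_j.\]
\end{lem}
\begin{proof}
By convexity, $A_j\in\gamma_j\cM_j$ during the first $T$ updates. Let $w=\exp(-\|\Y1\|_{A_j}^2)$. Lemmas~\ref{lem:good} and~\ref{lem:bad} give $|\Psi-V|\le V^*/10+O(\lambda_j)$ on $\cM_j$. So the maximizer $M$ of $\Psi$ satisfies $V^*\le\frac{10}9\Psi(M)+O(\lambda_j)$. If the filter stops, then $V^*\lesssim\lambda_j/\gamma$, and Lemma~\ref{lem:bad} gives the stated bound.

If it does not stop, then Lemma~\ref{lem:bad} with $t=t'=1$ gives
\[\Av_B[w\|\Y1\|_M^2]\ge\Psi(M)-V^*/5-O(\lambda_j)\ge5\lambda_j/\gamma.\]
The update multiplies $w_i$ by $e^{-x}\le1-x/2$, where $x=\gamma_j\|\Y1_i\|_M^2/T\le1$. Hence $\Av_Bw$ drops by at least
\[\frac{5\gamma_j\lambda_j}{2\gamma T}=\frac5{2T}\cdot\frac{\rho+\Lambda^{10}\rho^2}{1+\Lambda^{10}(\rho+\rho^2)}\ge\frac{5\eps}{4T},\]
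where we used $\eps\le\min(1,\rho)$. Initially $\Av_Bw\le\eps$, so there are fewer than $T$ updates.
\end{proof}

\subsection{Contraction}\label{sec:contract}

\begin{lem}\label{lem:main}
For suitable absolute constants $\gamma$ and $\eps_1$, conditions (I)--(IV) imply that \textsc{SplitAndLearn} outputs $q$ with $\|q-p\|_{\cA_\ell}\lesssim\eps/\sqrt k$.
\end{lem}
\begin{proof}
Consider a round satisfying \eqref{eq:inv}, and let $q'$ be the new estimate. By (I),
\[\Av_G\sum_j\|\Y1\|_{A_j}^2\lesssim\sum_j\gamma_j(b_j^{-16}+b_j^4\rho^2)\lesssim\gamma.\]
For small $\gamma$, Jensen's inequality then gives $\Av w\ge1/4$. Let $w^\circ=\exp(-\sum_j\|\y1\|_{A_j}^2)$. We have
\[\Av[w]\sqrt k(q'-p)=\Av_G[w^\circ\y2]+\Av_G[(w-w^\circ)\y2]+\Av_G[w\sqrt k(p_i-p)]+\Av_B[w\sqrt k(\X2-p)].\]
We bound each term in the seminorm $\|\cdot\|_M$ for $M\in\cM_j$, and on a set $S\in\cA_\ell$.

By (III), the first term is $O(b_j^2\eps)$ in the seminorm and $O(\eps)$ on $S$. The third term is at most $2\delta\sqrt k\le2\eps$ in both senses. For the second term, note that
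\[|w_i-w_i^\circ|\le\sum_j\|h_i\|_{A_j}\big(2\|\y1_i\|_{A_j}+\|h_i\|_{A_j}\big).\]
By Cauchy--Schwarz and (I), that term is in both senses
\[\lesssim\sum_j\gamma_jb_j^2\rho\,(b_j^{-8}+b_j^2\rho)\lesssim\gamma\rho.\]
For the fourth term, $w$ is at most the weight produced by any one filter. So for arbitrary $M_j\in\cM_j$, Lemma~\ref{lem:filter} and \eqref{eq:inv} give
\[\sum_j\Av_B\big[w\|\sqrt k(\X2-p)\|_{M_j}\big]\lesssim\sum_j\Big(\sqrt{\eps\lambda_j/\gamma}+\eps b_j^2\rho\Big)\lesssim\frac{\sqrt{\eps\rho}+\Lambda^5\sqrt\eps\,\rho}{\sqrt\gamma}\lesssim\sqrt{\frac{\eps_1}\gamma}\,\rho.\]
The last step uses $\eps\le\eps_1\rho$ and $\Lambda^{10}\eps\le\eps_1$. This bounds the fourth term in the seminorm. By (IV), it also bounds it on $S$, up to an additional $O(\eps)$.

Altogether, with $c=\gamma+\sqrt{\eps_1/\gamma}$,
\[\|\sqrt k(q'-p)\|_M\lesssim c\,b_j^2\rho,\qquad\sqrt k\,\|q'-p\|_{\cA_\ell}\lesssim c\rho.\]
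Choose $\gamma$ small, and then $\eps_1$ small. The first bound gives \eqref{eq:inv} for the next round. The last round has $\rho<2\eps/\eps_1$, so the second bound proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:basic}]
Take $\ell=n+\lceil\log(C/\beta)\rceil$, so that $\cA_\ell$ contains every subset of $[n]$. Appendix~\ref{app:large} treats $\eps>\eps_1/2$. Otherwise, pass to standard form by Lemma~\ref{lem:standard}. Use the single test set $\cM_0=\{M\succeq0:d_M\le1\}$, which lies in $\cK(1,(0))$. Here $\phi_0\lesssim\alpha+\delta\lesssim\eps$, so Lemma~\ref{lem:conc} gives (I)--(III). Condition (IV) holds with $M_0=\one_S\one_S^\top$. Now apply Lemma~\ref{lem:main}.
\end{proof}

\section{Optimal Error Under Shape Constraints}\label{sec:shape}

\begin{thm}\label{thm:shape}
Let $\eps\le0.49$ and $0<\beta<1/2$. Let $p$ be $(\eta,s)$-piecewise degree-$d$, and put $\ell=s(d+1)+\lceil\log(1/\beta)\rceil$. If $N\ge C\ell\log^{216}(2k)$, then an algorithm running in time $\mathrm{poly}(n,N,k,\ell)$ outputs, with probability at least $1-\beta$, a distribution $\hat p$ with
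\[\tv(\hat p,p)\lesssim\eta+\delta+\frac\eps{\sqrt k}+\sqrt{\frac\ell{Nk}}.\]
For arbitrary $N$, the same holds with the last term multiplied by $\log^8(2k)$.
\end{thm}

We will in fact learn an arbitrary $p$ in $\cA_\ell$ norm. The following known result converts this to total variation.

\begin{lem}[\cite{ADLS17}; see {\cite[Lemma 5.1]{CLM20a}}]\label{lem:adls}
Let $p$ be $(\eta,s)$-piecewise degree-$d$, and let $\ell\ge Cs(d+1)$. Given a distribution $q$ with $\|q-p\|_{\cA_\ell}\le\zeta$, one can compute a distribution $\hat p$ with $\tv(\hat p,p)\lesssim\eta+\zeta$ in time $\mathrm{poly}(n,s,d,1/\zeta)$.
\end{lem}

\subsection{Multiscale Test Sets}

Assume standard form. Let $\nu$ be the pooled empirical distribution of all batches, and let $J=\lceil\log_2\sqrt k\rceil$. For $0\le j\le J$, mark a point $z$ if the interval $(\nu([z-1]),\nu([z])]$ contains a multiple of $2^{-j}/\ell$. Let $\Pi_j$ be the partition of $[n]$ into the marked singletons and the maximal unmarked intervals, which we call \emph{gaps}.

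There are at most $3\cdot2^j\ell$ cells in $\Pi_j$, and each gap has $\nu$-mass less than $2^{-j}/\ell$. The partitions are nested, and a gap of $\Pi_{j-1}$ contains at most three cells of $\Pi_j$. Let $\cC_0=\Pi_0$. For $j\ge1$, let $\cC_j$ be the set of cells of $\Pi_j$ that lie in gaps of $\Pi_{j-1}$.

Call a map $u$ \emph{$j$-admissible} if it takes a constant value $u_I$ on each $I\in\cC_j$, vanishes elsewhere, and satisfies $\|u_I\|\le1$ and $\sum_I\|u_I\|^2\le6\ell$. We use one of two families of test sets.
\begin{itemize}
\item The \emph{separate family} has $\Lambda=J+1$. The set $\cM_j$ consists of the Gram matrices of $j$-admissible maps.
\item The \emph{joint family} has $\Lambda=1$. Its one set consists of the Gram matrices of sums $u=\sum_{j\le J}u_j$, where $u_j$ is $j$-admissible and $\|u(z)\|\le1$ for all $z$.
\end{itemize}
All constraints are linear in the joint Gram matrix of the vectors $u_I$, so these sets are described by semidefinite programs. The separate sets are closed under $M\mapsto d_Md_M^\top$, because $\|u_I\|^4\le\|u_I\|^2$.

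\subsection{Deterministic Conditions}

\begin{lem}\label{lem:contain}
With probability $1-O(e^{-\ell})$, the following hold. In the separate family, $\cM_j\subseteq\cK(2^{-j/2},(0,1,\dots,j))$. The joint set lies in $\cK(1,R)$ for a fixed list $R$ of length at most $(J+1)^2$. Both families satisfy (IV).
\end{lem}
\begin{proof}
Since $|G|\ge N/2$, the distribution $\nu$ is at least half the pooled distribution of the good batches. Apply the VC inequality for each $r\ge0$, with failure probability $e^{-4^r\ell}$. We find that
\begin{equation}\label{eq:mass}
p(S)\le2\nu(S)+\delta+O\big(2^r\sqrt{\ell/(Nk)}\big)\le2\nu(S)+O(2^r/\sqrt k)
\end{equation}
for all $r$ and every union $S$ of at most $24\cdot4^r\ell$ intervals.

Let $u$ be $j$-admissible. For $r<j$, group together the cells with $2^{-r-1}<\|u_I\|\le2^{-r}$. Put the remaining cells of $\cC_j$ in group $j$. Then group $r$ has at most $24\cdot4^r\ell$ cells. For $j\ge1$, each cell has $\nu$-mass at most $2^{1-j}/\ell$. By \eqref{eq:mass} and $1/\sqrt k\le2^{1-j}$, group $r$ has $p$-mass at most $C_04^r2^{-j}$ for a suitable $C_0$. For $j=0$ this is trivial. This proves the first claim, and concatenating the lists proves the second.

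For (IV), fix $S\in\cA_\ell$. In each $\Pi_j$, at most $2\ell$ cells meet both $S$ and its complement, and these cells are gaps. Let $S_{\le j}$ be the union of the cells of $\Pi_j$ contained in $S$. Then $S_0=S_{\le0}$ and $S_j=S_{\le j}\setminus S_{\le j-1}$ are unions of at most $6\ell$ cells of $\cC_0$ and $\cC_j$, respectively. The remainder $S\setminus S_{\le J}$ lies in a union $S^+$ of at most $2\ell$ gaps of $\Pi_J$. By \eqref{eq:mass}, $p(S^+)\lesssim1/\sqrt k$. For $X\in\Delta^n$, the masses of the remainder under $X$ and $p$ differ by at most $X(S^+)+p(S^+)$. Hence
\[|(X-p)(S)|\le|(X-p)(S_{\le J})|+|(X-p)(S^+)|+O(1/\sqrt k).\]
The indicator of $S_j$ is $j$-admissible, and that of $S^+$ is $J$-admissible. In the separate family, take $M_j=\one_{S_j}\one_{S_j}^\top$, and average $M_J$ with $\one_{S^+}\one_{S^+}^\top$. In the joint family, average the matrices of $S_{\le J}$ and $S^+$.
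\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:shape}]
Increase $\ell$ by a constant factor, so that Lemma~\ref{lem:adls} applies and the failure probabilities sum to at most $\beta$. Appendix~\ref{app:large} treats $\eps>\eps_1/2$. Otherwise, pass to standard form, which preserves the lower bound on $N$. By Lemmas~\ref{lem:main}, \ref{lem:adls} and~\ref{lem:contain}, it remains to check (I)--(III).

If $\eps\le\eps_1(J+1)^{-100}$, use the separate family. Here $D_j=b_j$ and $\sigma_j^2=2^{-j}$. Moreover $\delta\le2^{1-j}\eps$ and $\eps^{1/4}\le b_j^{-25}$. So
\[\phi_j\lesssim b_j^8(2^{-j/8}+\eps^{1/4})\,\eps\lesssim b_j^{-17}\eps.\]
Also $\ip{d_M,p}+1/k\lesssim b_j^22^{-j}\lesssim b_j^{-16}$. Lemma~\ref{lem:conc} now gives (I)--(III).

If $\eps>\eps_1(J+1)^{-100}$, use the joint family. The lower bound on $N$ gives $(J+1)^8\alpha\le\eps$. Therefore $\phi_0\lesssim(J+1)^8(\alpha+\eps/\sqrt k)\lesssim\eps$. Since $\ip{d_M,p}\le1$, Lemma~\ref{lem:conc} again gives (I)--(III).

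For arbitrary $N$, perform the reduction of Lemma~\ref{lem:standard} with $C\ell\log^{16}(2k)$ in place of $\ell$. This ensures $(J+1)^8\alpha\le\eps$, and we use the joint family.
\end{proof}

\section{Uniform Concentration}\label{sec:conc}

This section proves Lemma~\ref{lem:conc}. We work with the $L^\ell$ norm over the good data and one random split. By Jensen's inequality, the resulting bounds also hold after averaging over splits. Sums run over $i\in G$. We let $y_i=\sqrt k(X_i-p_i)$, where in this section $X_i$ is the frequency vector of a single part $z_{i1},\dots,z_{ik}$. We write $y_i'$ for an independent copy.

\subsection{Linear Forms}

The first lemma is a version of Chevet's inequality.

\begin{lem}\label{lem:chevet}
Let $m\ge\ell$ and $Z(\theta)=\max_{S\in\cA_m}|\sum_i\theta_iy_i(S)|$. Every fixed bounded $\Theta\subset\R^G$ satisfies
\[\Ln{\sup_{\theta\in\Theta}Z(\theta)}\lesssim\sqrt m\,\rad(\Theta)+\wid(\Theta).\]
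\end{lem}
\begin{proof}
Symmetrizing over the individual samples and applying Fact~\ref{fact:dudley} gives $\E Z(\theta)\lesssim\sqrt m\|\theta\|_2$. Changing $z_{ia}$ changes $Z(\theta)$ by at most $|\theta_i|/\sqrt k$. By the bounded differences inequality, $Z(\theta)\lesssim\|\theta\|_2(\sqrt m+\sqrt t)$ with probability at least $1-e^{-t}$.

Take the sets $T_h$ of Fact~\ref{fact:mm}, and choose $h_0$ with $m\le2^{h_0}<2m$. For $x\ge C$, a union bound shows that with probability at least $1-e^{-xm/2}$:
\begin{itemize}
\item $Z(\theta)\lesssim\sqrt{xm}\,\|\theta\|_2$ for all $\theta\in T_{h_0}$;
\item $Z(\theta-\theta')\lesssim\sqrt x\,2^{h/2}\|\theta-\theta'\|_2$ for all $h>h_0$, $\theta\in T_h$ and $\theta'\in T_{h-1}$.
\end{itemize}
Since $Z$ is a seminorm, telescoping along nearest points gives $\sup_\Theta Z\lesssim\sqrt x(\sqrt m\rad(\Theta)+\wid(\Theta))$. Integrate over $x$, using $m\ge\ell$.
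\end{proof}

Now fix $\cK=\cK(\sigma,R)$ with $|R|=D$, and put $\tau=(\sigma+\alpha)^{1/3}$. Let $\cS_r$ consist of the unions of at most $24\cdot4^r\ell$ intervals that have $p$-mass at most $C_04^r\sigma^2$. Let $\cV_r=\{2^{-r}\one_S:S\in\cS_r\}$. Since $\delta\le2\sigma^2$, these sets also have $p_i$-mass $O(4^r\sigma^2)$. Applying Fact~\ref{fact:groth} to each pair of summands in Definition~\ref{def:K} gives, for every matrix $Q$,
\begin{equation}\label{eq:groth}
\sup_{M\in\cK}|\ip{M,Q}|\le8\sum_{r,r'\in R}\ \max_{v\in\cV_r,\,v'\in\cV_{r'}}|\ip{v,Qv'}|.
\end{equation}
Write $a(v)$ for the vector $(\ip{v,y_i})_{i\in G}$.

\begin{lem}\label{lem:local}
For every $r$ and every fixed $\theta\in\R^G$,
\[\Ln{\max_{v\in\cV_r}\|a(v)\|_2}\lesssim\tau\sqrt N,\qquad\Ln{\max_{v\in\cV_r}|\ip{\theta,a(v)}|}\lesssim2^r\tau\sqrt\ell\,N^{1/4}\|\theta\|_4.\]
\end{lem}
\begin{proof}
Let $m=24\cdot4^r\ell$ and $\zeta=2^r(\sigma+\alpha)$, so that $\sqrt m\lesssim\zeta\sqrt N$. All bounds below are in $L^\ell$, uniformly over $S\in\cS_r$.

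If $\zeta\ge1$, Lemma~\ref{lem:chevet} for the unit ball gives $\|a(\one_S)\|_2\lesssim\zeta\sqrt N$, which proves the first claim. Suppose $\zeta<1$, and let $h=\lceil\zeta N\rceil$. Outside its $h$ largest entries, a unit vector has entries at most $h^{-1/2}$. Hence
\[\|a(\one_S)\|_2\le\sup_{\theta\ h\text{-sparse unit}}|\ip{\theta,a(\one_S)}|+h^{-1/2}\|a(\one_S)\|_1.\]
By Lemma~\ref{lem:chevet}, the supremum is $\lesssim\sqrt m+\sqrt{h\log(eN/h)}\lesssim\zeta^{1/3}\sqrt N$. We have $\E|y_i(S)|\lesssim2^r\sigma$. So Fact~\ref{fact:sym} and Lemma~\ref{lem:chevet} give $\|a(\one_S)\|_1\lesssim2^r\sigma N+\sqrt{mN}\lesssim\zeta N$. Thus $\|a(\one_S)\|_2\lesssim\zeta^{1/3}\sqrt N\le2^r\tau\sqrt N$, as required.

For the second claim, normalize $\|\theta\|_4=N^{1/4}$, so that $\|\theta\|_2\le\sqrt N$. Symmetrize over the samples, and apply Fact~\ref{fact:dudley} with $c_{ia}=\theta_i/\sqrt k$. By Lemma~\ref{lem:chevet} applied to the vector $(\theta_i^2)$,
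\[H^2=\max_{S\in\cS_r}\sum_i\theta_i^2X_i(S)\lesssim4^r\sigma^2N+\sqrt{mN}\lesssim4^r\tau^3N.\]
Therefore $|\ip{\theta,a(\one_S)}|\lesssim\sqrt m\,(4^r\tau^3N)^{1/3}N^{1/6}\lesssim4^r\tau\sqrt{N\ell}$. Multiply by $2^{-r}$.
\end{proof}

\subsection{Quadratic Forms}

For $\cU\subseteq[0,1]^G$, let $\chi(\cU)=\E\sup_{u\in\cU}|\sum_ig_ig_i'u_i|$, where $g,g'$ are independent standard Gaussian vectors.

\begin{lem}\label{lem:prod}
Fix signs $\varepsilon_i$ and a set $\cU\subseteq[0,1]^G$. For all $r,r'$, with suprema over $v\in\cV_r$, $v'\in\cV_{r'}$ and $u\in\cU$,
\begin{align}
\Ln{\sup\Big|\sum_i\varepsilon_i\ip{v,y_i}\ip{v',y_i'}\Big|}&\lesssim\tau\sqrt{N\ell},\label{eq:signs}\\
\Ln{\sup\Big|\sum_iu_i\ip{v,y_i}\ip{v',y_i'}\Big|}&\lesssim\tau\sqrt{N\ell}+\sqrt\ell\,N^{1/4}\sup\|u\|_4+\chi(\cU).\label{eq:weights}
\end{align}
\end{lem}
\begin{proof}
By symmetry, assume $r\le r'$. Condition on $y$. Apply Lemma~\ref{lem:chevet} to $y'$ with $\Theta=\{\varepsilon\circ a(v)\}$ or $\Theta=\{u\circ a(v)\}$. This gives the bound $\sqrt\ell\rad(\Theta)+2^{-r}\wid(\Theta)$. By Lemma~\ref{lem:local}, the first term has norm $O(\tau\sqrt{N\ell})$.

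For the second term, use Minkowski's inequality to take the $L^\ell$ norm with the Gaussian vector $g$ in $\wid(\Theta)$ held fixed. For \eqref{eq:signs}, apply Lemma~\ref{lem:local} with $\theta=g\circ\varepsilon$, and use $\E\|g\|_4\lesssim N^{1/4}$. For \eqref{eq:weights}, apply Lemma~\ref{lem:chevet} to $y$ and the set $g\circ\cU$. Its radius is at most $\|g\|_4\sup\|u\|_4$, and its expected width is $\chi(\cU)$.
\end{proof}

Let $\Sigma=\mathrm{diag}(p)-pp^\top$ and $\psi=D^2(\tau\alpha+\delta)$. Note that $0\le\ip{M,\Sigma}\le\ip{d_M,p}\lesssim D^2\sigma^2$ on $\cK$.

\begin{lem}\label{lem:square}
For fixed signs $\varepsilon_i$,
\[\Ln{\sup_{M\in\cK}\Big|\sum_i\varepsilon_i\big(\|y_i\|_M^2-\ip{M,\Sigma}\big)\Big|}\lesssim N\psi.\]
\end{lem}
\begin{proof}
By \eqref{eq:groth}, it suffices to bound $\sum_i\varepsilon_i(\ip{v,y_i}\ip{v',y_i}-\ip{v,\Sigma v'})$ by $O(\tau\sqrt{N\ell}+N\delta)$, uniformly over $\cV_r\times\cV_{r'}$ with $r\le r'$. With $\bar v_i=v-\ip{v,p_i}\one$, we have
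\[\ip{v,y_i}\ip{v',y_i}=\frac1k\sum_{a,b}\bar v_i(z_{ia})\,\bar v_i'(z_{ib}).\]

We decouple the terms with $a\ne b$. Their sum is four times the expected sum over $a\in P$ and $b\notin P$, for a uniformly random $P\subseteq[k]$. For fixed $P$, we may replace the samples with $b\notin P$ by those of $y'_i$ without changing the joint law. The result is a conditional expectation of the process in \eqref{eq:signs}. By Jensen's inequality, these terms contribute $O(\tau\sqrt{N\ell})$.

For the terms with $a=b$, let $f=(v-\ip{v,p}\one)\circ(v'-\ip{v',p}\one)$. Then $\ip{f,p}=\ip{v,\Sigma v'}$. So these terms, minus $\ip{v,\Sigma v'}$, sum to $\ip{f,y_i}/\sqrt k+O(\delta)$. The vector $2^{r+r'}f$ is a bounded combination of four indicators of unions of $O(4^{r'}\ell)$ intervals. By Lemma~\ref{lem:chevet}, the total contribution is $O(\sqrt{N\ell/k}+N\delta)$. Finally, $1/\sqrt k\lesssim\tau$.
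\end{proof}

\subsection{The Weights}

Return to the sets $\cK_j$, and let $\tau_j,\psi_j$ be the corresponding parameters. For a nonempty set $\mathcal J$ of indices, let $\cU_{\mathcal J}$ be the set of vectors with entries
\[u_i=1-\exp\Big(-\sum_{j\in\mathcal J}\|\y1_i\|_{A_j}^2\Big),\qquad A_j\in b_j^4\cK_j.\]

\begin{lem}\label{lem:weights}
Both $\wid(\cU_{\mathcal J})$ and $\chi(\cU_{\mathcal J})$ have $L^\ell$ norm $O(N\omega)$, where $\omega=\sum_{j\in\mathcal J}b_j^4\psi_j$.
\end{lem}
\begin{proof}
We first show that for every fixed $I\subseteq G$, with $N'=|I|$ and random signs,
\begin{equation}\label{eq:subset}
\Ln{\E_\varepsilon\sup_u\Big|\sum_{i\in I}\varepsilon_iu_i\Big|}\lesssim(N'/N)^{1/3}N\omega.
\end{equation}
If $N'\le\ell$, the left side is at most $N'\le N'^{1/3}\ell^{2/3}=(N'/N)^{1/3}N\alpha^{4/3}$, and $\alpha^{4/3}\le\omega$.

If $N'>\ell$, remove the function $1-e^{-x}$ by contraction. Then apply Lemma~\ref{lem:square} to the batches in $I$. This is allowed because its proof used only $|G|\le N$, $\ell\le N$ and $\delta\le2\sigma^2$. The left side of \eqref{eq:subset} is then
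\[\lesssim\sum_{j\in\mathcal J}b_j^4D_j^2\Big(\big(\sigma_j+\sqrt{\ell/N'}\big)^{1/3}\sqrt{N'\ell}+N'\delta+\sigma_j^2\sqrt{N'}\Big),\]
where the last term accounts for $\ip{M,\Sigma}\sum_{i\in I}\varepsilon_i$. This is $O((N'/N)^{1/3}N\omega)$.

Now let $\xi_i$ be $g_i$ or $g_ig_i'$. Write $\sum_i\xi_iu_i=\int_0^\infty\sum_{i:|\xi_i|>x}\sgn(\xi_i)u_i\,dx$. The signs are independent of the magnitudes. By Minkowski's inequality, \eqref{eq:subset} and concavity, the required norm is $\lesssim N\omega\int_0^\infty\Pr(|\xi_1|>x)^{1/3}dx\lesssim N\omega$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:conc}]
We bound each supremum in $L^\ell$.

\emph{Second moments.} By Lemma~\ref{lem:square} with all signs positive, $\frac1N\sum_i\|y_i\|_M^2$ exceeds $\ip{d_M,p}$ by $O(\psi_j)=O(\phi_j)$, uniformly on $\cK_j$. By Lemma~\ref{lem:chevet} for the unit ball, $\max_{S\in\cA_\ell}(\frac1N\sum_iy_i(S)^2)^{1/2}\lesssim1$.

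\emph{Condition (II).} The weights are $1-u_i$ with $u\in\cU_{\{j\}}$. The second moment bound gives
\[\sup_u\frac1N\sum_iu_i^4\le\sup_u\frac1N\sum_iu_i\lesssim b_j^4(D_j^2\sigma_j^2+\psi_j)\lesssim b_j^4D_j^2\tau_j^3.\]
Condition on $\y1$, which fixes $\cU_{\{j\}}$ and is independent of $\y2,\y3$. By \eqref{eq:groth} and Lemmas~\ref{lem:prod} and~\ref{lem:weights}, the supremum in (II) has norm
\[\lesssim D_j^2\big(\tau_j\alpha+b_jD_j^{1/2}\tau_j^{3/4}\alpha+b_j^4\psi_j\big)\lesssim\phi_j.\]

\emph{Condition (III).} Let $\mathcal J$ contain all indices. The weight vectors form a set of radius at most $\sqrt N$ and width at most $\sqrt N+\wid(\cU_{\mathcal J})$. Condition on $\y1$, and apply Lemmas~\ref{lem:chevet} and~\ref{lem:weights}. For each $r$, the supremum of $2^{-r}|x(S)|$ over the weights and over unions of $24\cdot4^r\ell$ intervals has norm $O(\alpha+\omega)$. By Definition~\ref{def:K}, $\|x\|_M$ is at most twice a sum of $D_j$ such suprema when $M\in\cK_j$. If $\Lambda=1$, then $D_0(\alpha+\omega)\lesssim\phi_0\lesssim\eps$. Otherwise $\alpha+\omega\lesssim\sum_j\phi_j\lesssim\eps$ and $D_j\le b_j$. So the two suprema in (III) have norms $O(b_j\eps)$ and $O(\eps)$.

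A random variable exceeds $eb_j$ times its $L^\ell$ norm with probability at most $(eb_j)^{-\ell}$. Since $\ell\ge2$, these probabilities sum to $O(e^{-\ell})$. Together with \eqref{eq:phi}, this proves the lemma.
\end{proof}

\section{A Computational Barrier}\label{sec:lower}

Fix $0<\eps\le0.49$; constants in this section may depend on $\eps$. Let $\ell\to\infty$ and $\ell\le N\le\ell^{1.01}$, with $\eps N$ an integer. Let $\cL$ be the set of powers of two in $[\ell^{1.05},\ell^{1.1}]$. Put $h=|\cL|=\Theta(\log\ell)$ and $n=2\max\cL$. For $L\in\cL$, \emph{level $L$} consists of the $L$ unit Haar vectors $\varphi_i\in\R^n$ supported on dyadic intervals of length $n/L$.

We define two distributions on matrices $W$ with $N$ rows and one column for each of these Haar vectors. Under $\mathbb Q$, the entries are independent standard Gaussians. To sample from $\mathbb P$:
\begin{itemize}
\item Draw $x$ with independent symmetric entries. At level $L$, the entry has magnitude $\kappa_L^{-1/2}$ with probability $\kappa_L=\ell/(hL)$, and is zero otherwise.
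\item Draw a uniformly random $B\subset[N]$ of size $\eps N$, with complement $G$. Let $a\perp\one$ be the unit vector that is constant on $B$, and constant and positive on $G$.
\item Output $W=(I-aa^\top)W_0+a(x+g)^\top/\sqrt2$, where $W_0\sim\mathbb Q$ and $g$ is standard Gaussian.
\end{itemize}
Thus the row space of $W$ contains a noisy copy of a vector that is sparse at every level.

\begin{thm}\label{thm:lower}
There are constants $c,C>0$ such that, with $k=n^C$, the following hold.
\begin{enumerate}
\item[(a)] Every polynomial $f$ of degree at most $\ell^{1/5}$ has $|\E_{\mathbb P}f-\E_{\mathbb Q}f|\le o(1)\sqrt{\mathrm{Var}_{\mathbb Q}f}$.
\item[(b)] Suppose a polynomial time algorithm learns every $4\ell$-piece histogram on $[n]$ from $N$ untrusted batches with $\delta=0$, with probability $2/3$ and total variation error at most $c\sqrt{\ell\log k/(Nk)}$. Then a polynomial time test accepts with probability at least $2/3-o(1)$ under $\mathbb P$, and $o(1)$ under $\mathbb Q$.
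\end{enumerate}
\end{thm}

If no such test exists, then error $O(1/\sqrt k)$ requires $N=\Omega(\ell\log k)$.

\begin{proof}[Proof of (a)]
Let $H_r$ be the orthonormal Hermite polynomials, and let $\tilde x=(x+g)/\sqrt2$. Given $a$, the likelihood ratio is $\prod_i\sum_r\E[H_r(\tilde x_i)]\,H_r((W^\top a)_i)$. For an independent copy $a'$, the squared norm of the degree-$m$ part of $d\mathbb P/d\mathbb Q$ is therefore
\[\E\ip{a,a'}^m\sum_{\sum_ir_i=m}\ \prod_i\big(\E H_{r_i}(\tilde x_i)\big)^2.\]
We have $\E H_r(\tilde x_i)=2^{-r/2}\E H_r(x_i)$, which vanishes for $r=1,2,3$. So at most $2^mn^{m/4}$ terms are nonzero. Since $|H_r(t)|\le(C(1+|t|))^r$ and $\kappa_L\ge\ell^{-0.11}$, each is at most $(C\ell^{0.11})^m$. Hoeffding's inequality for $|B\cap B'|$ gives $\E|\ip{a,a'}|^m\le(Cm/N)^{m/2}$. The squared norm is thus at most $(C\sqrt m\,\ell^{-0.115})^m$. The sum over $1\le m\le\ell^{1/5}$ is $o(1)$, and Cauchy--Schwarz gives (a).
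\end{proof}

\begin{proof}[Proof of (b)]
\emph{Building batches.} Add the same independent $\mathcal N(0,\frac{\eps}{2|G|}I)$ vector to every row of $W$. Note that $\one_G/\sqrt{|G|}=\sqrt{1-\eps}\,\one/\sqrt N+\sqrt\eps\,a$. So under $\mathbb P$, given $x$ and $B$, the sum of the rows in $G$ divided by $\sqrt{|G|}$ has law $\mathcal N(\sqrt{\eps/2}\,x,I)$. Their orthonormal contrasts are independent standard Gaussians. Hence these rows are independent draws from $\mathcal N(\mu,I)$, where $\mu=\sqrt{\eps/(2|G|)}\,x$.

Extend each row by fresh standard Gaussians for the other nonconstant Haar vectors. Map a row $r$ to $(k/n)\one+\sqrt{k/n}\sum_ir_i\varphi_i$. Round the first $n-1$ coordinates to the nearest integers, and choose the last so that the sum is $k$. Output a batch with these counts in random order, or any batch if a count is negative. Let
\[p=\one/n+(nk)^{-1/2}\sum_i\mu_i\varphi_i.\]
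Compare the counts from a row in $G$ with the multinomial counts of $k$ draws from $p$. By Stirling's formula, their point probabilities agree up to a factor $1+O(n^{O(1)}/\sqrt k)$ within distance $n\sqrt k$ of $kp$. Both laws have mass $e^{-\Omega(n)}$ elsewhere. For large $C$, the batches in $G$ are therefore jointly within $o(1)$ of good batches from $p$. An adversary can draw the other batches from their conditional law.

With probability $1-o(1)$, each level of $x$ has $(1+o(1))\ell/h$ nonzero entries. Then $p$ has at most $4\ell$ pieces, and the learner's guarantee applies.

\emph{The test.} Let $\varphi_i'$ be the sign pattern of $\varphi_i$, and let $\theta=\sqrt{\eps h/(2|G|\ell k)}$. Then $\ip{\varphi_i',p}=\theta\sgn(x_i)$. Given the output $\hat p$, set $z_i=\sgn\ip{\varphi_i',\hat p}$ if $|\ip{\varphi_i',\hat p}|>\theta/2$, and $z_i=0$ otherwise. Let $z^L$ be the restriction of $z$ to level $L$. Accept if some $z^L$ has at most $\ell$ nonzero entries and $\|Wz^L\|_2\ge\ell^{1.02}$.

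Under $\mathbb Q$, a union bound shows that with probability $1-o(1)$, every such sparse sign vector $z$ has $\|Wz\|_2\lesssim\sqrt\ell(\sqrt N+\sqrt{\ell\log\ell})\lesssim\ell^{1.005}$. So the test rejects.

Under $\mathbb P$, for small $c$ a successful learner has $\|\hat p-p\|_1\le\ell\theta/10$. Among any Haar vectors with disjoint supports, at most $\ell/5$ can then have $z_i\ne\sgn(x_i)$. In particular, each $z^L$ has at most $\ell$ nonzero entries. Since $\sum_L\kappa_L=o(1)$, with probability $1-o(1)$ all but $o(\ell)$ of the nonzero $x_i$ have disjoint Haar supports. Hence $\sum_iz_i\sgn(x_i)\ge\ell/2$, and some level has
\[\ip{x,z^L}\ge\frac{\ell}{2h}\,\kappa_L^{-1/2}\ge\frac{\ell^{1.025}}{2\sqrt h}.\]
Also $|\ip{g,z^L}|\le\ell\|g\|_\infty\lesssim\ell\sqrt{\log\ell}$. So $\|Wz^L\|_2\ge\ip{x+g,z^L}/\sqrt2\ge\ell^{1.02}$, and the test accepts.
\end{proof}

\appendix
\section{A Constant Fraction of Bad Batches}\label{app:large}

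For $\eps_1/2<\eps\le0.49$, the usual variance filter \cite{DK23} suffices. We include the argument for completeness.

Perform the reduction of Lemma~\ref{lem:standard} with $\eps_1/2$ in place of $\eps$. The new parameter $\eps'$ lies in $[\eps_1/2,\eps_1]$, so our goal is error $O(1/\sqrt k)$. Let $\cM$ be the test set of Theorem~\ref{thm:basic} or the joint set of Section~\ref{sec:shape}, as appropriate. The proofs of (I) and (IV) used only \eqref{eq:standard} and $|G|\ge N/2$, so both conditions hold. By (I),
\[\frac1N\sum_{i\in G}k\|X_i-p\|_M^2\le C\qquad\text{for all }M\in\cM.\]

Start with weights $w_i=1/N$. Let $\mu$ be the weighted mean of the $X_i$. Choose $M\in\cM$ to maximize $V=\sum_iw_it_i$, where $t_i=k\|X_i-\mu\|_M^2$. If $V\le100C$, output $\mu$. Otherwise, multiply each $w_i$ by $1-t_i/\max_{i':w_{i'}>0}t_{i'}$ and repeat. Each step sets a weight to zero, so there are at most $N$ steps.

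We claim that the filter always removes at least as much bad weight as good weight. Suppose this has held so far. Then the total bad and good weights satisfy $W_B/(W_B+W_G)\le0.49$ and $W_G\ge0.02$. Let $\mu_G$ be the weighted mean of the good batches. The between-group variance is at most the total variance, which gives $kW_G\|\mu_G-\mu\|_M^2\le0.49V$. Since $\mu_G$ minimizes the weighted squared distance to the good batches, $V>100C$ implies
\[\sum_{i\in G}w_it_i\le C+0.49V\le V/2.\]
So the next step also removes at least as much bad weight as good weight.

On termination, every $M\in\cM$ satisfies
\[kW_G\|\mu-p\|_M^2\le2\sum_{i\in G}w_ik\big(\|X_i-\mu\|_M^2+\|X_i-p\|_M^2\big)\le202C.\]
Condition (IV) with $X=\mu$ now gives $\|\mu-p\|_{\cA_\ell}\lesssim1/\sqrt k$. \qed

\end{document}
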